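\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcounter{para}[subsection]
\renewcommand{\thepara}{\thesubsection.\alph{para}}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara.\ #1.}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Real loci of Calabi--Yau manifolds]{Real loci of Calabi--Yau manifolds\\
--- a stable Nash theorem and exotic spheres ---}
\author{Claude}
\date{Autonomous unpublished manuscript}

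\begin{abstract}
We study which closed manifolds are real loci, and hence embedded special
Lagrangian submanifolds, of simply connected projective Calabi--Yau manifolds.
We solve the stable form of this problem: for large $k$, the product
$M\times S^{k}$ is such a real locus if and only if $M$ is orientable.
Without stabilization, we realize every homotopy sphere of dimension at
least five which bounds a parallelizable manifold. In particular, all 28
homotopy seven-spheres are real loci in a single family of Calabi--Yau
sevenfolds.
\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Take the double cover of $\PP^{2}$ branched along a smooth real sextic. It is a
K3 surface, and its real points form a closed orientable surface. The surfaces
which occur as real loci of K3 surfaces make up a finite list, due to Kharlamov
and Nikulin (see \cite{DIK}). This should be compared with the theorem of Nash
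and Tognoli \cite{Nash,Tog}, by which every closed smooth manifold is the real
locus of some smooth projective variety. This paper asks how much of that
theorem survives, in higher dimensions, when the canonical bundle is required
to be trivial.

By a \textit{Calabi--Yau manifold} we mean a smooth projective variety $X$ of
dimension $n\geq2$ such that $X(\CC)$ is connected and simply connected, $K_{X}$
is trivial, and $H^{i}(X,\cO_{X})=0$ for $0<i<n$. It is called real if it is
defined over $\RR$. Our problem is then:
\begin{center}
\textit{Which closed manifolds are diffeomorphic to $X(\RR)$ for a real
Calabi--Yau manifold $X$?}
\end{center}

This problem has two sources. The first is Koll\'ar's program relating the
canonical class to the topology of the real locus \cite{Ko1,Ko2}. For uniruled
varieties, restrictions are known in every dimension $\geq2$ by the theorem of
Viterbo and Eliashberg \cite{Kh}. Calabi--Yau manifolds are the borderline case.
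The second source is calibrated geometry, since $X(\RR)$ is special Lagrangian
for a Ricci-flat metric. Real loci were used in this way by Bryant \cite{Br1},
and recently by Chiu, Platt and Spicer \cite{CPS}. Special Lagrangian spheres,
with their standard smooth structure, have also been obtained by analytic
methods \cite{HS,CL}. Bryant \cite{Br2} realized every closed oriented
three-manifold as the real locus of a Calabi--Yau threefold, but that threefold
is a noncompact neighborhood of its real locus. For compact $X$ we know of no
general realization theorem. We also know of no earlier example of an exotic
sphere embedded as a special Lagrangian in a compact Calabi--Yau manifold.

Our two results are the following.

\medskip
\noindent$\bullet$ \underline{The stable Nash theorem}:

\begin{thm}\label{thm:A}
Let $M$ be a closed smooth manifold. There is an integer $k_{0}$ such that,
for each $k\geq k_{0}$, the following are equivalent:
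\begin{enumerate}
\item $M\times S^{k}$ is diffeomorphic to the real locus of a real Calabi--Yau
manifold;
\item $M$ is orientable.
\end{enumerate}
The Calabi--Yau manifold can be taken to be a double cover of a smooth rational
variety.
\end{thm}

In particular, every finitely presented group is the fundamental group of an
embedded special Lagrangian submanifold of a compact simply connected
Calabi--Yau manifold.

\medskip
\noindent$\bullet$ \underline{Exotic spheres}:

\begin{thm}\label{thm:B}
Let $n\geq5$. Every homotopy $n$-sphere which bounds a parallelizable manifold
is diffeomorphic to the real locus of a real Calabi--Yau manifold of dimension
$n$. For fixed $n$, these Calabi--Yau manifolds can be chosen in one connected
smooth family over $\CC$.
\end{thm}

This covers all the spheres of Milnor and Kervaire, and all homotopy spheres of
dimensions $7$ and $11$. The same class of spheres appears in the conjecture of
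Boyer, Galicki and Koll\'ar on Sasaki--Einstein metrics \cite{BGK}, proved by
Liu, Sano and Tasin \cite{LST}. It also appears in the restrictions on
Lagrangian homotopy spheres in $T^{*}S^{n}$ found in \cite{Ab,EKS}. We do not
classify real loci in a fixed dimension, and we do not treat homotopy spheres
which bound no parallelizable manifold.

The difficulty in both theorems is that adjunction limits the degrees of the
defining equations. For example, Brieskorn's model \cite{Bri} of the Milnor
seven-sphere,
\[
\zeta_{1}^{2}+\zeta_{2}^{2}+\zeta_{3}^{2}+\zeta_{4}^{3}+\zeta_{5}^{5}=0,
\qquad|\zeta|^{2}=1,
\]
consists of three real equations of degrees $5,5,2$ in $\RR^{10}$. For a
Calabi--Yau complete intersection in $\PP^{10}$ the degrees must add up to $11$.
We therefore compactify by a tower of projective bundles, in which each new
variable doubles the degree allowed in the earlier ones. Placed over a suitable
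Grassmannian, such a tower gives Theorem \ref{thm:A}.

For Theorem \ref{thm:B} one more step is needed. The number of spheres grows
faster than any exponential in $n$, so the usual Brieskorn family does not fit
in the tower. We replace it by a single hypersurface with very many $E_{8}$
singularities. Its intersections with concentric round spheres run through all
the required diffeomorphism types.

Section \ref{sec:towers} introduces the towers and the Calabi--Yau manifolds
they contain. Section \ref{sec:real} shows how to prescribe the real locus.
Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:Nash} and
\ref{sec:exotic}, respectively. Two numerical computations are placed in the
appendices.

\section{\textbf{Towers of projective bundles}}\label{sec:towers}

\subsection{The basic step}

The model case is the curve $y^{2}=f(x)$ with $\deg f=4$. It is an anticanonical
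divisor in the bundle $\PP(\cO\oplus\cO(2))$ over $\PP^{1}$, and the degree
allowed in $x$ is twice the degree allowed in $y$. We put this in a form which
can be iterated. Iterated projective bundles are used in a similar way to
construct Fano varieties of high degree \cite[Chap.~5]{Deb}.

All varieties in this section are defined over $\RR$, and $\PP(E)$ denotes the
bundle of rank one quotients of $E$.

\begin{defn}\label{def:adm}
A smooth projective geometrically connected variety $B$ is \textit{admissible}
if $-K_{B}$ is globally generated, and there is a dense Zariski open subset
$U\subset B$ such that $U(\CC)$ is simply connected and the morphism defined by
$|-K_{B}|$ is injective on $U(\CC)$.
\end{defn}

A point and a Grassmannian are admissible, with $U=B$. For an admissible $B$ and
an integer $r\geq1$, we put
\[
B[r]:=\PP\big(\cO_{B}^{\oplus r}\oplus\cO_{B}(-K_{B})\big).
\]
Let $\pi:B[r]\to B$ be the projection and $H$ the tautological class. The
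summands give homogeneous coordinates on the fibers,
\[
y_{1},\dots,y_{r}\in H^{0}(H),\qquad e\in H^{0}(H+\pi^{*}K_{B}).
\]

\begin{lem}\label{lem:step}
The following hold:
\begin{enumerate}
\item $-K_{B[r]}=(r+1)H$.
\item For $d\geq0$,
\[
H^{0}(B[r],dH)=\bigoplus_{|\alpha|\leq d}y^{\alpha}e^{d-|\alpha|}\,
H^{0}\big(B,-(d-|\alpha|)K_{B}\big).
\]
\item $H$ is globally generated. The open set
$U[r]:=\pi^{-1}(U)\cap\{e\neq0\}$ is simply connected, and the morphism defined
by $|H|$ is injective on it.
\end{enumerate}
In particular, $H$ is nef and big, and $B[r]$ is admissible.
\end{lem}

\begin{proof}
Write $B[r]=\PP(E)$. Then (1) follows from
$K_{\PP(E)}=-(r+1)H+\pi^{*}(K_{B}+\det E)$ and $\det E=-K_{B}$, and (2) follows
from $\pi_{*}\cO(dH)=\mathrm{Sym}^{d}E$.

The class $H$ is globally generated because $E$ is. The set $U[r]$ is the total
space of $\cO_{U}(-K_{B})^{\oplus r}$, with fiber coordinates $y_{i}/e$, so it is
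simply connected. Two of its points in different fibers are separated by the
sections $e\sigma$ with $\sigma\in H^{0}(-K_{B})$. Two points in the same fiber
are separated by the functions $y_{i}/(e\sigma)$, where $\sigma$ does not vanish
at the base point. This proves (3). The same properties then hold for every
positive multiple of $H$.
\end{proof}

\subsection{Towers and their complete intersections}

\para{Affine coordinates}
Let $B$ be admissible and $L:=\cO_{B}(-K_{B})$. A \textit{tower} over $B$ is a
variety
\[
P=B[r_{1}][r_{2}]\cdots[r_{l}]\qquad(l\geq1).
\]
We write $H_{j}$ and $e_{j}$ for the class $H$ and the section $e$ of the $j$-th
step, pulled back to $P$. From now on $H$ means $H_{l}$. We set
\[
T:=\{e_{1}\cdots e_{l}\neq0\}\subset P,\qquad
\delta_{1}:=1,\qquad\delta_{j+1}:=(r_{j}+1)\delta_{j}.
\]
On $T$, the section $e_{1}$ identifies $H_{1}$ with $L$, and $e_{j+1}$ identifies
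$H_{j+1}$ with $(r_{j}+1)H_{j}$. Hence $H_{j}|_{T}\simeq L^{\delta_{j}}$, and $T$
is the total space of $\bigoplus_{j}(L^{\delta_{j}})^{\oplus r_{j}}$ over $B$.

We denote the fiber coordinates of the $j$-th step by
$\eta_{j,1},\dots,\eta_{j,r_{j}}$ and give them the degree $\delta_{j}$. Applying
Lemma \ref{lem:step}(2) repeatedly, we see that restriction to $T$ gives
\begin{equation}\label{eq:sections}
H^{0}(P,dH)=\bigoplus_{\deg\eta^{\alpha}\leq d\delta_{l}}\eta^{\alpha}\,
H^{0}\big(B,L^{d\delta_{l}-\deg\eta^{\alpha}}\big).
\end{equation}

\para{Calabi--Yau complete intersections}\label{para:CY}
Suppose that the last step has $r_{l}=2s-1$, so that $-K_{P}=2sH$. Put
$N=\dim P$, and assume that $n:=N-s\geq2$. Let
\[
\cU\subset H^{0}(P,2H)^{\oplus s}
\]
be the Zariski open set of tuples $F=(F_{1},\dots,F_{s})$ which vanish
transversally on $P(\CC)$. It is defined over $\RR$, and it is nonempty by
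Bertini's theorem. We write $X_{F}$ for the zero locus of $F$. When $B$ is a
point, the $X_{F}$ are toric complete intersections of the type studied by
Batyrev and Borisov \cite{BB}.

\begin{prop}\label{prop:CY}
For every $F\in\cU(\CC)$, the variety $X_{F}$ is a Calabi--Yau manifold of
dimension $n$.
\end{prop}

\begin{proof}
We work over $\CC$. The canonical bundle of $X=X_{F}$ is trivial by adjunction.
Since $H$ is nef and big, the Kawamata--Viehweg theorem \cite[Thm.~4.3.1]{Laz}
gives
\[
H^{i}(P,\cO_{P})=0\quad(i>0),\qquad H^{i}(P,-2jH)=0\quad(i<N,\ j\geq1).
\]
By Serre duality, $H^{N}(P,-2jH)$ vanishes for $j<s$ and is one dimensional for
$j=s$. The terms of the Koszul resolution of $\cO_{X}$ are sums of copies of
$\cO(-2jH)$ with $0\leq j\leq s$. It follows that $H^{i}(X,\cO_{X})$ is one
dimensional for $i=0,n$ and zero otherwise. In particular $X$ is nonempty and
connected.

The $X_{F}$ form a smooth proper family over the connected space $\cU(\CC)$. So it
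is enough to show that one of them is simply connected. We use the Lefschetz
theorem in the following form \cite[Part II, Sect.~1.2]{GM}: if $V$ is a smooth
connected variety of dimension $\geq3$, and $V\to\PP^{a}$ is a morphism with
finite fibers, then the inverse image of a general hyperplane is connected and
has the same fundamental group as $V$.

Let $V_{0}\subset P$ be the simply connected open set given by Lemma
\ref{lem:step}(3). Choose $F_{1},\dots,F_{s}$ general, one after the other, and
put $V_{j}=V_{j-1}\cap\{F_{j}=0\}$. For $j\leq s$, the variety $V_{j-1}$ is smooth
of dimension at least $n+1\geq3$, and $|2H|$ is injective on it. By induction,
$V_{s}$ is connected and simply connected. It is a dense Zariski open subset of
the smooth variety $X_{F}$, so $\pi_{1}(V_{s})\to\pi_{1}(X_{F})$ is surjective.
\end{proof}

\section{\textbf{Prescribing the real locus}}\label{sec:real}

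\subsection{Real loci as special Lagrangian submanifolds}

We recall a standard fact (cf.~\cite{Br1}).

\begin{lem}\label{lem:SL}
Let $X$ be a real Calabi--Yau manifold and $A$ an ample line bundle defined over
$\RR$. Then $X(\RR)$ is orientable. It is totally geodesic and special Lagrangian
for the Ricci-flat K\"ahler form $\omega\in c_{1}(A)$.
\end{lem}

\begin{proof}
The line $H^{0}(X,K_{X})$ has a generator $\Omega$ defined over $\RR$. Its
restriction to $X(\RR)$ is a real volume form. Let $\iota$ be complex
conjugation. Then $-\iota^{*}\omega$ is a Ricci-flat K\"ahler form in
$c_{1}(A)$, so it equals $\omega$ by the uniqueness in the Calabi--Yau theorem
\cite{Yau}. Thus $\iota$ is an isometry, and both $\omega$ and
$\mathrm{Im}\,\Omega$ vanish on its fixed locus.
\end{proof}

\subsection{Removing the real points at infinity}

We keep the notation of \ref{para:CY}. The class $2H$ is a square, so the
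corresponding real line bundle on $P(\RR)$ is canonically oriented. Hence a real
section of $2H$ has a well-defined sign at each real point.

\begin{prop}\label{prop:real}
Let $F_{1},\dots,F_{s}$ be real sections of $2H$, and let $Z$ be their common
zero set in $T(\RR)$. Assume that
\begin{enumerate}
\item $F_{1},\dots,F_{s}$ vanish transversally along $Z$;
\item $F_{s}>0$ on $T(\RR)$ outside a compact subset of $T(\RR)$.
\end{enumerate}
Then there are tuples $F'\in\cU(\RR)$, arbitrarily close to
$(F_{1},\dots,F_{s})$, such that $X_{F'}(\RR)$ is diffeomorphic to $Z$.
\end{prop}

\begin{proof}
Let $Q$ be the sum of the squares of a real basis of $H^{0}(P,H)$. It is positive
on $P(\RR)$, because $H$ is globally generated. We obtain a smooth map
\[
f=(f_{1},\dots,f_{s}):=(F_{1}/Q,\dots,F_{s}/Q):P(\RR)\longrightarrow\RR^{s}.
\]
Choose an open set $D$ which contains the compact set in (2) and has compact
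closure $\overline{D}$ in $T(\RR)$. Then $f_{s}>0$ on $T(\RR)\setminus D$. Since
$P$ is smooth, $T(\RR)$ is dense in $P(\RR)$. So every point of
$P(\RR)\setminus T(\RR)$ is a limit of points of $T(\RR)\setminus\overline{D}$,
and
\begin{equation}\label{eq:nonneg}
f_{s}\geq0\quad\text{on }P(\RR)\setminus D.
\end{equation}

The map $f$ has no zeros on $\overline{D}\setminus D$, and $0$ is a regular value
of $f|_{D}$. Therefore $f|_{D}$ is a proper submersion over a small ball around
$0$. By Ehresmann's theorem, its fiber over $(0,\dots,0,-\varepsilon)$ is
diffeomorphic to $Z$ for small $\varepsilon>0$. By (\ref{eq:nonneg}), this is the
whole fiber of $f$ in $P(\RR)$. In other words, the tuple
\[
(F_{1},\dots,F_{s-1},F_{s}+\varepsilon Q)
\]
vanishes transversally on the compact manifold $P(\RR)$, and its real zero set is
diffeomorphic to $Z$. The same is true for all nearby real tuples. Finally,
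$\cU(\RR)$ is dense in the space of real tuples, since it is the complement of a
proper algebraic subset.
\end{proof}

\begin{rem}
No assumption is made on the complex zeros of the $F_{i}$, or on their real zeros
outside $T$. In our applications there are many such zeros, and they are
singular.
\end{rem}

\section{\textbf{The stable Nash theorem}}\label{sec:Nash}

\subsection{Embeddings into a Grassmannian}

A regular level set in Euclidean space is stably parallelizable. To realize an
arbitrary tangent bundle we need a base $B$ other than a point. The Grassmannian
$G(r,2r+1)$ of $r$-planes in a space of dimension $2r+1$ has the required
property.

\begin{lem}\label{lem:Gr}
Let $M$ be a closed manifold of dimension $m$, and let $r>m$. Then $M$ embeds into
$G(r,2r+1)(\RR)$ with trivial normal bundle.
\end{lem}

\begin{proof}
Put $G=G(r,2r+1)(\RR)$, and let $S$ be the tautological bundle. From
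$TG=\mathrm{Hom}(S,S^{\perp})$ and $S\simeq S^{*}$ we obtain
$[TG]=(2r+1)[S]-[S]^{2}$ in $KO(G)$. With $\xi=[S]-r$, this reads
\begin{equation}\label{eq:TG}
[TG]=r(r+1)+\xi-\xi^{2}.
\end{equation}

Let $I\subset KO(M)$ be the ideal of elements of virtual rank zero. It is
nilpotent, because $M$ is a finite complex. Put $\tau=[TM]-m\in I$, and define
$\xi_{0}=0$ and $\xi_{i+1}=\tau+\xi_{i}^{2}$. By induction,
$\xi_{i+1}-\xi_{i}\in I^{i+1}$. Hence the sequence is eventually equal to an
element $\xi_{M}\in I$, which satisfies $\xi_{M}-\xi_{M}^{2}=\tau$.

We now use the stability theorems for vector bundles on a complex of dimension
$m$ \cite{Hus}. Since $r>m$, we have $\xi_{M}=[S_{M}]-r$ for a bundle $S_{M}$ of
rank $r$, and $S_{M}$ is a subbundle of the trivial bundle of rank $2r+1$. This
defines a map $M\to G$. It is homotopic to an embedding, because
$\dim G=r(r+1)\geq2m+1$. By (\ref{eq:TG}), the normal bundle of this embedding is
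stably trivial. Its rank exceeds $m$, so it is trivial.
\end{proof}

\subsection{The double covers}

Let $o_{M}=\det TM$ be the orientation line bundle. The following statement needs
no orientability assumption.

\begin{prop}\label{prop:Nash}
Let $M$ be a closed manifold. For all sufficiently large $k$, the sphere bundle
$S(o_{M}\oplus\RR^{k})$ over $M$ is diffeomorphic to the real locus of a real
Calabi--Yau manifold, which is a double cover of a smooth rational variety.
\end{prop}

\begin{proof}
Take $B=G(r,2r+1)$ and $M\subset B(\RR)$ as in Lemma \ref{lem:Gr}. Let $c$ be the
codimension of $M$, and let $M\times\RR^{c}\subset B(\RR)$ be a tubular
neighborhood. The real line bundle defined by $L=\cO(-K_{B})$ restricts to
$o_{M}$ on $M$, because the normal bundle is trivial.

\smallskip
\noindent\textit{Step 1: approximation on the base.}
Choose a smooth function $\varphi_{0}$ on $B(\RR)$ which equals $|x|^{2}-1$ on
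$M\times\{|x|\leq2\}$ and is positive elsewhere. Then $0$ is a regular value of
$\varphi_{0}$. We approximate it in the classical way \cite{Sei}.

Let $\sigma_{i}$ be a real basis of $H^{0}(B,L)$, and put
$q=\sum\sigma_{i}^{2}$. Since $L$ is very ample, the functions
$\sigma_{i}\sigma_{j}/q$ embed $B(\RR)$ into a Euclidean space. So polynomials in
these functions are dense in $C^{1}(B(\RR))$. We can therefore find $a\geq1$ and a
real section $h\in H^{0}(B,L^{2a})$ such that, with $\varphi=h/q^{a}$, each of
the functions
\[
\varphi_{t}=(1-t)\varphi_{0}+t\varphi\qquad(0\leq t\leq1)
\]
has $0$ as a regular value. We fix $a$ and $h$.

\smallskip
\noindent\textit{Step 2: the equation.}
Let $l$ be any integer with $2^{l-1}\geq a$. Consider the tower
$P=B[1]\cdots[1]$ with $l$ steps. Here $s=1$ and $\delta_{j}=2^{j-1}$, and $T$ is
the total space of $L\oplus L^{2}\oplus\cdots\oplus L^{2^{l-1}}$, with fiber
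coordinates $\eta_{1},\dots,\eta_{l}$. By (\ref{eq:sections}),
\begin{equation}\label{eq:F}
F:=h\,q^{2^{l-1}-a}+\sum_{j=1}^{l}\eta_{j}^{2}\,q^{2^{l-1}-2^{j-1}}
\end{equation}
is a real section of $2H$. On $T(\RR)$ we have
\[
F=q^{2^{l-1}}\big(\varphi+\|\eta\|^{2}\big),\qquad
\|\eta\|^{2}:=\sum_{j=1}^{l}\eta_{j}^{2}/q^{2^{j-1}}.
\]
Here $\|\eta\|^{2}$ is a Euclidean metric on the real vector bundle
$T(\RR)\to B(\RR)$. In particular $F>0$ outside a compact subset of $T(\RR)$.

\smallskip
\noindent\textit{Step 3: the real zeros.}
Let $Z_{t}\subset T(\RR)$ be the zero set of $\varphi_{t}+\|\eta\|^{2}$. At a point
of $Z_{t}$ with $\eta\neq0$, this function has a nonzero derivative along the
fiber. At a point with $\eta=0$ we have $\varphi_{t}=0$, and hence
$d\varphi_{t}\neq0$. Moreover, all $Z_{t}$ lie in one compact set. Thus they are
the fibers of a proper submersion onto $[0,1]$, and $Z_{1}$ is diffeomorphic to
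$Z_{0}$.

The real line bundles defined by $L^{2^{j-1}}$ are trivial for $j\geq2$. So over
$M\times\RR^{c}$, the Euclidean bundle $T(\RR)$ is isomorphic to the pull-back of
$o_{M}\oplus\RR^{l-1}$. This gives
\[
Z_{0}=\{|x|^{2}+\|\eta\|^{2}=1\}=S(o_{M}\oplus\RR^{k}),\qquad k=c+l-1.
\]

By Propositions \ref{prop:real} and \ref{prop:CY}, there is a real section $F'$
close to $F$ such that $X_{F'}$ is a Calabi--Yau manifold with real locus
$S(o_{M}\oplus\RR^{k})$. The coefficient of $\eta_{l}^{2}$ in $F'$ is a constant
close to $1$. Hence $X_{F'}$ is a double cover of the $(l-1)$-th stage of the
tower, which is smooth and rational. As $l$ varies we obtain every
$k\geq c+\lceil\log_{2}a\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $M$ is orientable, then $S(o_{M}\oplus\RR^{k})=M\times S^{k}$ and Proposition
\ref{prop:Nash} applies. Conversely, if $M\times S^{k}$ is the real locus of a
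Calabi--Yau manifold, it is orientable by Lemma \ref{lem:SL}. Then $M$ is
orientable too.
\end{proof}

\begin{cor}
Every finitely presented group is the fundamental group of a connected, totally
geodesic, embedded special Lagrangian submanifold of a Calabi--Yau manifold.
\end{cor}

\begin{proof}
Such a group is the fundamental group of a closed connected orientable
four-manifold $M$. Apply Theorem \ref{thm:A} with $k\geq\max(k_{0},2)$, and then
Lemma \ref{lem:SL}.
\end{proof}

\section{\textbf{Exotic spheres as real loci}}\label{sec:exotic}

\subsection{Homotopy spheres and Brieskorn singularities}

We state the classical results which we use.

\para{The groups $bP_{n+1}$}\label{para:bP}
For $n\geq5$, let $bP_{n+1}$ be the group of oriented homotopy $n$-spheres which
bound parallelizable manifolds. By Kervaire and Milnor \cite{KM}, it is trivial
for even $n$. For $n\equiv1\bmod4$ it has order at most two and is generated by
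the Kervaire sphere. For $n=4m-1$ it is finite cyclic, and it has a generator
$\Sigma_{1}$ such that
\begin{equation}\label{eq:sign}
\partial W=\frac{\mathrm{sign}(W)}{8}\,\Sigma_{1}
\end{equation}
whenever $W$ is a compact oriented parallelizable $4m$-manifold bounded by a
homotopy sphere. Combined with the known order of the image of the
$J$-homomorphism \cite{Ad,Qu}, their results give
\begin{equation}\label{eq:order}
|bP_{4m}|=a_{m}\,2^{2m-2}(2^{2m-1}-1)\cdot
\mathrm{numerator}\Big(\frac{|B_{2m}|}{4m}\Big).
\end{equation}
Here $B_{2m}$ is the Bernoulli number, and $a_{m}$ is $1$ for even $m$ and $2$ for
odd $m$. In particular $|bP_{8}|=28$ and $|bP_{12}|=992$.

\para{Brieskorn singularities}\label{para:Bri}
Let $p\geq3$ and $b_{0},\dots,b_{p}\geq2$. The hypersurface
$\sum\zeta_{i}^{b_{i}}=0$ meets the unit sphere of $\CC^{p+1}$ transversally, in a
manifold $\Sigma(b_{0},\dots,b_{p})$ of dimension $2p-1$. This link bounds the
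Milnor fiber, which is parallelizable and has the homotopy type of a bouquet of
$p$-spheres. The following facts are proved in \cite{Bri}; see also \cite{Mi1}.
\begin{enumerate}
\item If two of the $b_{i}$ are each coprime to all the other exponents, then the
link is a homotopy sphere. The intersection form of the Milnor fiber is then
unimodular.
\item For odd $p$, the link $\Sigma(2,\dots,2,3)$ is the Kervaire sphere.
\item For even $p$, the signature of the Milnor fiber is $\tau^{+}-\tau^{-}$.
Here $\tau^{+}$, respectively $\tau^{-}$, counts the integer vectors $(j_{i})$ with
$0<j_{i}<b_{i}$ such that $\sum j_{i}/b_{i}$ lies in $(0,1)$, respectively $(1,2)$,
modulo $2$. For $p=2m$ and exponents $(2,\dots,2,3,5)$, the signature is
$(-1)^{m}8$.
\end{enumerate}

\subsection{A toric tower}\label{sub:toric}

Let $n\geq5$ be odd. We take a point as the base and consider
\[
P=\mathrm{pt}[2]\underbrace{[1]\cdots[1]}_{n-4}[5].
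\]
Then $\dim P=n+3$, $s=3$ and $T=\mathbb{A}^{n+3}$. We define the \textit{weight}
of a coordinate to be its degree divided by $\delta_{l}$. In decreasing order,
the weights are
\[
1,\ 1,\ 1,\ 1,\ 1,\quad\frac{1}{2},\ \frac{1}{4},\ \dots,\ \frac{1}{2^{n-4}},
\quad\frac{1}{3\cdot2^{n-4}},\ \frac{1}{3\cdot2^{n-4}}.
\]
By (\ref{eq:sections}), $H^{0}(P,2H)$ is the space of polynomials of weighted
degree at most $2$.

We group the real coordinates in consecutive pairs, and read each pair as the real
and imaginary part of a complex number. This identifies $T(\RR)$ with
$\CC^{\nu+3}$, where $\nu=(n-3)/2$. Give each complex coordinate $\zeta_{i}$ the
larger of its two weights:
\begin{equation}\label{eq:weights}
\begin{array}{c|ccccccccc}
 & \zeta_{1} & \zeta_{2} & \zeta_{3} & \zeta_{4} & \zeta_{5} & \cdots
 & \zeta_{\nu+2} & \zeta_{\nu+3}\\ \hline
\text{weight} & 1 & 1 & 1 & 4^{-1} & 4^{-2} & \cdots & 4^{-(\nu-1)}
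 & \frac{2}{3}\cdot4^{-\nu}
\end{array}
\end{equation}
In particular, $\zeta_{3+j}$ has weight at most $4^{-j}$ for $1\leq j\leq\nu$.

\begin{prop}\label{prop:link}
Let $g\in\CC[\zeta_{1},\dots,\zeta_{\nu+3}]$ have weighted degree at most $2$ for
the weights (\ref{eq:weights}). Suppose that the equations $g=0$ and
$|\zeta-c|^{2}=R^{2}$ cut out a manifold $\Sigma\subset\CC^{\nu+3}$ transversally.
Then $\Sigma$ is diffeomorphic to $X_{F'}(\RR)$ for some $F'\in\cU(\RR)$.
\end{prop}

\begin{proof}
The real polynomials $F_{1}=\mathrm{Re}\,g$, $F_{2}=\mathrm{Im}\,g$ and
$F_{3}=|\zeta-c|^{2}-R^{2}$ have weighted degree at most $2$. So they are sections
of $2H$. The trivialization of $2H$ on $T$ is the square of a trivialization of
$H$, so the sign of a section is the sign of the polynomial. Both assumptions of
Proposition \ref{prop:real} are therefore satisfied.
\end{proof}

\subsection{A hypersurface with many $E_{8}$ singularities}

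Brieskorn's family $\Sigma(2,\dots,2,3,6k-1)$ exhausts $bP_{4m}$, but for large
$m$ most of its members violate the degree bound in Proposition \ref{prop:link}.
We spread the degree over $m-1$ variables, in such a way that the degrees
multiply.

Let $m\geq2$ and $q_{1},\dots,q_{m-1}\geq1$. On $\CC^{2m+1}$, with coordinates
$\zeta=(x,y,z,u,v)$ and $x,y\in\CC^{m-1}$, we define
\begin{equation}\label{eq:g}
g=\sum_{i=1}^{m-1}y_{i}\,(x_{i}^{q_{i}}-1)+z^{2}+u^{3}+v^{5},\qquad V=g^{-1}(0).
\end{equation}
The hypersurface $V$ contains the linear space $\Pi=\{y=0,\ z=u=v=0\}$. The
critical set of $g$ is
\[
\Lambda=\{\zeta\in\Pi\mid x_{i}^{q_{i}}=1\text{ for all }i\},
\]
which has $q_{1}\cdots q_{m-1}$ points. Near each of them, the functions
$x_{i}^{q_{i}}-1$ can replace the $x_{i}$ as coordinates. So $g$ has the Brieskorn
singularity with exponents $(2,\dots,2,3,5)$ at every point of $\Lambda$.

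Fix a point $c\in\Pi\setminus\Lambda$ whose distances to the points of $\Lambda$
are pairwise distinct. Let $0\leq k\leq|\Lambda|$. By Sard's theorem, we can choose
a closed ball $D_{k}$ with center $c$ which contains exactly $k$ points of
$\Lambda$, all in its interior, and whose boundary is transversal to $V$.

\begin{prop}\label{prop:sum}
The manifold $V\cap\partial D_{k}$ is a homotopy sphere. It represents
$(-1)^{m}k\,\Sigma_{1}$ in $bP_{4m}$.
\end{prop}

\begin{proof}
\textit{Step 1: $C:=V\cap D_{k}$ is contractible.}
For $0\leq t\leq1$, the map
\[
(x,y,z,u,v)\longmapsto(x,\,t^{30}y,\,t^{15}z,\,t^{10}u,\,t^{6}v)
\]
multiplies $g$ by $t^{30}$ and does not increase the distance to $c$. So these
maps form a deformation retraction of $C$ onto the convex set $\Pi\cap D_{k}$.

\smallskip
\noindent\textit{Step 2: smoothing.}
Choose disjoint Milnor balls $\beta_{1},\dots,\beta_{k}$ in the interior of $D_{k}$,
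around the points of $\Lambda\cap D_{k}$. Put
\[
E=D_{k}\setminus\bigcup_{j}\mathrm{int}\,\beta_{j},\qquad C_{0}=V\cap E.
\]
Then $0$ is a regular value of $g$ on the compact manifold $E$ and on its boundary.
By Ehresmann's theorem, $g^{-1}(\varepsilon)\cap E$ is diffeomorphic to $C_{0}$ for
small $\varepsilon\neq0$. Hence the smooth manifold
\[
W:=g^{-1}(\varepsilon)\cap D_{k}
\]
has boundary diffeomorphic to $V\cap\partial D_{k}$. It is obtained from $C_{0}$ by
attaching the Milnor fibers $\Phi_{j}=g^{-1}(\varepsilon)\cap\beta_{j}$ along the
links $L_{j}=V\cap\partial\beta_{j}$. The space $C$ is obtained from $C_{0}$ by
attaching cones over the same links.

\smallskip
\noindent\textit{Step 3: the topology of $W$.}
All $L_{j}$ and $\Phi_{j}$ are connected and simply connected. Therefore $C_{0}$ and
$W$ are connected, and van Kampen's theorem gives
\[
\pi_{1}(W)\simeq\pi_{1}(C_{0})\simeq\pi_{1}(C)=1.
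\]
By excision and Step 1,
\[
H_{i}\Big(W,\bigsqcup\Phi_{j}\Big)\simeq H_{i}\Big(C_{0},\bigsqcup L_{j}\Big)
\simeq H_{i}(C,\Lambda\cap C)=0\qquad(i\geq2).
\]
Thus $\bigoplus_{j}H_{i}(\Phi_{j})\to H_{i}(W)$ is an isomorphism for $i\geq2$. It
follows that the reduced homology of $W$ is free and concentrated in degree $2m$.
Since the $\Phi_{j}$ are disjoint, the intersection form of $W$ is the orthogonal
sum of their intersection forms. By \ref{para:Bri}, it is unimodular of signature
$(-1)^{m}8k$. By Lefschetz duality and the exact sequence of $(W,\partial W)$, the
boundary $\partial W$ is a homology sphere.

\smallskip
\noindent\textit{Step 4: the boundary is simply connected.}
The function $|\zeta-c|^{2}$ is strictly plurisubharmonic on $W$. It takes its
maximum exactly on $\partial W$, which is a regular level set. A small perturbation
in the interior makes it a Morse function which is still strictly
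plurisubharmonic. Its critical points then have index at most $2m$
(cf.~\cite[\S7]{Mi2}). Hence $W$ is obtained from a collar of $\partial W$ by
attaching handles of index at least $2m\geq4$. This gives
$\pi_{1}(\partial W)\simeq\pi_{1}(W)=1$, so $\partial W$ is a homotopy sphere.

Finally, $W$ has trivial normal bundle in $\CC^{2m+1}$, and it is connected with
nonempty boundary. So it is parallelizable \cite[Lem.~3.4]{KM}. The claim now
follows from (\ref{eq:sign}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

If $n$ is even, only the standard sphere is in question. It is the real locus of
the Calabi--Yau hypersurface
$x_{0}^{n+2}=x_{1}^{n+2}+\cdots+x_{n+1}^{n+2}$ in $\PP^{n+1}$.

Let $n$ be odd. We show that every element of $bP_{n+1}$ arises from Proposition
\ref{prop:link}, up to orientation. The resulting varieties are Calabi--Yau by
Proposition \ref{prop:CY}, and they all belong to the smooth family over the
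connected space $\cU(\CC)$. The standard sphere is given by $g=\zeta_{1}$.

\para{The case $n\equiv1\bmod4$}
Take $g=\zeta_{4}^{3}+\sum_{i\neq4}\zeta_{i}^{2}$ and the unit sphere. The weighted
degree of $g$ is $2$. The link is the Kervaire sphere, by \ref{para:Bri}(2).

\para{The case $n=7$}
Here $\nu=2$, and the weights (\ref{eq:weights}) are
$1,1,1,\frac{1}{4},\frac{1}{24}$. So
\[
g=\zeta_{1}^{2}+\zeta_{2}^{2}+\zeta_{3}^{2}+\zeta_{4}^{a}+\zeta_{5}^{b}
\]
is allowed whenever $a\leq8$ and $b\leq48$. In Appendix \ref{app:seven} we list
exponents in this range whose links are $k\Sigma_{1}$ for $k=1,\dots,14$. Since
$|bP_{8}|=28$, these are all the nonzero elements up to orientation.

\para{The case $n=4m-1$ with $m\geq3$}
Here $\nu=2m-2$. We name the coordinates as follows:
\[
(\zeta_{1},\dots,\zeta_{2m+1})
=(z,\ y_{1},\ y_{2},\ u,\ v,\ y_{3},\dots,y_{m-1},\ x_{1},\dots,x_{m-1}).
\]
Then $z$ and the $y_{i}$ have weight at most $1$. The weights of $u$ and $v$ are
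$\frac{1}{4}$ and $\frac{1}{16}$, and $x_{i}$ has weight at most $4^{-(m+i-1)}$.
Therefore the polynomial (\ref{eq:g}) with
\[
q_{i}=4^{m+i-1}\qquad(1\leq i\leq m-1)
\]
has weighted degree at most $2$. Its number of critical points is
\[
|\Lambda|=\prod_{i=1}^{m-1}4^{m+i-1}=2^{(m-1)(3m-2)}.
\]
By Lemma \ref{lem:count} in Appendix \ref{app:count}, this is at least $|bP_{4m}|$.
So the spheres $(-1)^{m}k\,\Sigma_{1}$ with $0\leq k\leq|\Lambda|$, given by
Proposition \ref{prop:sum}, exhaust $bP_{4m}$. This completes the proof. \qed

\begin{cor}
For each $n\geq5$, there is a single closed simply connected symplectic manifold
of dimension $2n$, with $c_{1}=0$, in which every element of $bP_{n+1}$ occurs as
the fixed locus of an antisymplectic involution.
\end{cor}

\begin{proof}
The case of even $n$ is clear. For odd $n$, choose a K\"ahler form on $P(\CC)$
which changes sign under complex conjugation. By Moser's argument, its restrictions
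to the $X_{F}$ with $F\in\cU(\CC)$ are all symplectomorphic. For real $F$, complex
conjugation is an antisymplectic involution of $X_{F}$ with fixed locus
$X_{F}(\RR)$.
\end{proof}

\appendix

\section{\textbf{Signatures in dimension seven}}\label{app:seven}

Let $a,b>1$ be odd and coprime. Then $\Sigma(2,2,2,a,b)$ is a homotopy sphere. In
\ref{para:Bri}(3), the sum $\sum j_{i}/b_{i}$ equals $\frac{3}{2}+t$, where
$t=\frac{i}{a}+\frac{j}{b}$ with $0<i<a$ and $0<j<b$. A pair $(i,j)$ counts
positively if $\frac{1}{2}<t<\frac{3}{2}$, and negatively otherwise. The
substitution $(i,j)\mapsto(a-i,b-j)$ replaces $t$ by $2-t$. So the signature is
\[
\tau(a,b)=(a-1)(b-1)-4\,\#\Big\{(i,j)\ \Big|\ i,j>0,\
\frac{i}{a}+\frac{j}{b}<\frac{1}{2}\Big\}.
\]

For $(a,b)=(3,6k-1)$, the set on the right has $k-1$ elements, and $\tau=8k$. The
condition $b\leq48$ allows $k=1,\dots,8$. For $a=5$, the set has
$\lfloor3b/10\rfloor+\lfloor b/10\rfloor$ elements, and we obtain the remaining
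values:
\[
\begin{array}{c|cccccc}
b & 29 & 33 & 37 & 39 & 43 & 47\\ \hline
\lfloor3b/10\rfloor+\lfloor b/10\rfloor & 10 & 12 & 14 & 14 & 16 & 18\\
\tau(5,b)/8 & 9 & 10 & 11 & 12 & 13 & 14
\end{array}
\]

\section{\textbf{A bound for the order of $bP_{4m}$}}\label{app:count}

\begin{lem}\label{lem:count}
For $m\geq3$, we have $|bP_{4m}|\leq2^{(m-1)(3m-2)}$.
\end{lem}

\begin{proof}
For $m=3$ this says $992\leq2^{14}$. In general, the tangent number
\[
T_{m}=2^{2m+1}(2^{2m}-1)\,\frac{|B_{2m}|}{4m}
\]
counts the alternating permutations of $2m-1$ letters. So it is a positive integer
not exceeding $(2m-1)!$, and it is divisible by the numerator of $|B_{2m}|/4m$.
From (\ref{eq:order}) we get
\[
|bP_{4m}|\leq2^{4m-2}(2m-1)!.
\]
It remains to check that $2^{4m-2}(2m-1)!\leq2^{(m-1)(3m-2)}$ for $m\geq4$. For
$m=4$ this is $2^{14}\cdot5040\leq2^{30}$. When $m$ increases by one, the left side
is multiplied by $32m(2m+1)$. The right side is multiplied by $2^{6m-2}$, which is
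larger.
\end{proof}

\end{document}
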